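\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Erg}{\mathcal{E}}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Shifts of finite type on full sets]{Embedding and isomorphism of multidimensional shifts of finite type on full sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a shift of finite type over a countably infinite amenable group, with no mixing assumption. We show that a free ergodic system $Z$ embeds in $X$ whenever $X$ carries a free measure of entropy greater than $h(Z)$ which is a factor of the product of $Z$ with a Bernoulli shift. The condition is also necessary, unless the image of $Z$ is a Gibbs measure. The same criterion governs Borel systems, modulo sets that are null for all invariant measures.

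It follows that $X$ is $t$-universal in the sense of Hochman if and only if it carries Bernoulli measures of entropy exceeding every $s<t$. In particular, among shifts of finite type whose measure of maximal entropy is unique and Bernoulli, entropy classifies the free parts up to Borel isomorphism on full sets. We also obtain an isomorphism criterion for arbitrary shifts of finite type, and show that each is universal relative to measures of zero entropy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Hochman \cite{H13} proved that a mixing shift of finite type (SFT) over $\mathbb Z$ contains a copy of every aperiodic Borel system of smaller entropy, once a set that is null for all invariant measures has been discarded. He deduced that entropy classifies the aperiodic parts of these shifts in the same sense. Boyle and Buzzi \cite{BB} went on to classify all Markov shifts, Burguet \cite{Bur} proved universality under weak specification, and Hochman \cite{H19} removed the null set from his theorem.

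Over $\mathbb Z^d$ with $d\ge2$, topological mixing does not imply universality, and the usual stronger mixing properties are not necessary for it \cite{CM}. Several sufficient conditions are known. Robinson and \c{S}ahin \cite{RS} embedded ergodic systems under the uniform filling property and a condition on periodic points. Chandgotia and Meyerovitch \cite{CM} embedded Borel systems, on full sets, in the presence of a flexible marker sequence; this covers colorings and planar domino tilings. Over general amenable groups, Downarowicz, Weiss, Wi\k{e}cek and Zhang \cite{DWWZ} embedded ergodic systems in subshifts with specification that contain a free point. Each of these conditions is a way of gluing prescribed patterns together.

We show that for SFTs no gluing hypothesis is needed. The obvious necessary condition for universality, that Bernoulli shifts embed, is sufficient. This is a special case of a sharp embedding criterion valid for every SFT over every countably infinite amenable group.

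\subsection{Borel systems and full sets}

Fix a countably infinite amenable group $G$ with identity $e$. A \emph{Borel system} is a Borel action of $G$ on a standard Borel space $Y$. We write $\Erg(Y)$ for the standard Borel space of its ergodic invariant probability measures, and $Y^{\fr}$ for the set of points with trivial stabilizer. The system is \emph{free} if $Y^{\fr}=Y$, and a measure is \emph{free} if it is carried by $Y^{\fr}$.

Following \cite{H13}, a Borel set is \emph{null} if every $\mu\in\Erg(Y)$ gives it measure zero, and \emph{full} if its complement is null. All embeddings and isomorphisms of Borel systems below are equivariant Borel maps defined on invariant full sets. We write $\cong$ for isomorphism in this sense.

By the ergodic decomposition theorem \cite{Var} there is an invariant Borel map $y\mapsto\mu_y\in\Erg(Y)$, defined on a full set, such that $\mu_y=\mu$ for $\mu$-a.e.\ $y$ and every $\mu\in\Erg(Y)$. For Borel $\Gamma\subseteq\Erg(Y)$ put $Y_\Gamma=\{y:\mu_y\in\Gamma\}$.

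\subsection{Universality and domination}

A Borel system is \emph{$t$-universal} if it contains an embedded copy of every free Borel system whose ergodic measures all have entropy less than $t$.

Let $\Omega=(\{0,1\}^{\mathbb N})^G$, with the shift action and the fair coin measure $\PP$. Given $\mu\in\Erg(Y)$ and a subshift $X$, a \emph{random map} from $\mu$ to $X$ is an equivariant measurable map $\Phi:Y\times\Omega\to X$, defined $\mu\times\PP$-a.e. Its \emph{joining} is the law of $(y,\Phi(y,\omega))$, and its \emph{image} is the law of $\Phi(y,\omega)$. Both are ergodic, because $\PP$ is mixing.

\begin{defn}
A free Borel system $Y$ is \emph{dominated} by $X$ if there is a Borel map $\mu\mapsto\lambda_\mu$ on $\Erg(Y)$ such that each $\lambda_\mu$ is the joining of a random map from $\mu$ to $X$ whose image $\nu_\mu$ is free and satisfies $h(\nu_\mu)>h(\mu)$.
\end{defn}

These random maps need not retain any information about $y$. They may ignore it altogether.

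\subsection{Main results}

From now on $X$ and $X'$ are subshifts of \emph{zero extender entropy}. This class contains all SFTs. It is defined in Section \ref{sec:sft}, as are the \emph{Gibbs measures}, which for an SFT are those whose conditional laws on finite sets are uniform. A measure is \emph{Bernoulli} if it is isomorphic to a nontrivial Bernoulli shift.

\begin{thm}\label{thm:universal}
For $t>0$ the following are equivalent.
\begin{enumerate}
\item $X$ is $t$-universal.
\item Every free ergodic system of entropy less than $t$ is isomorphic to an invariant measure on $X$.
\item For every $s<t$, $X$ carries a Bernoulli measure of entropy greater than $s$.
\item For every $s<t$, $X$ carries a free factor of $(\Omega,\PP)$ of entropy greater than $s$.
\end{enumerate}
\end{thm}

Thus one Bernoulli measure forces the presence of all free systems of lower entropy, including those of entropy zero. The implication (2)$\Rightarrow$(1) also upgrades every ergodic universality theorem for SFTs, such as the finite type case of \cite{DWWZ}, to Borel systems.

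\begin{thm}\label{thm:bernoulli}
Suppose that $X$ and $X'$ have the same entropy $h>0$ and that each has a Bernoulli measure of maximal entropy. Then every isomorphism between the parts of $X^{\fr}$ and $X'^{\fr}$ carrying the measures of entropy $h$ extends to an isomorphism $X^{\fr}\cong X'^{\fr}$. In particular, $X^{\fr}\cong X'^{\fr}$ if both measures of maximal entropy are unique.
\end{thm}

For mixing SFTs over $\mathbb Z$ these are the results of \cite{H13}. Both follow from our main theorem.

\begin{thm}\label{thm:main}
Let $Y$ be a free Borel system.
\begin{enumerate}
\item If $Y$ is dominated by $X$, then $Y$ embeds in $X$, and $X^{\fr}\sqcup Y\cong X^{\fr}$.
\item If $Y$ has an embedding in $X$ that sends no ergodic measure to a Gibbs measure, then $Y$ is dominated by $X$.
\end{enumerate}
\end{thm}

For a single system this gives an exact threshold. For a free ergodic system $Z$, let $c_X(Z)$ be the supremum of the entropies of the free measures on $X$ that are factors of $Z\times(\Omega,\PP)$, with $\sup\emptyset=-\infty$.

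\begin{cor}\label{cor:threshold}
If $h(Z)<c_X(Z)$, then $Z$ is isomorphic to a measure on $X$. If $h(Z)>c_X(Z)$, it is not. If $h(Z)=c_X(Z)$, any measure on $X$ isomorphic to $Z$ is a Gibbs measure.
\end{cor}

The last two theorems assume nothing about Bernoulli measures.

\begin{thm}\label{thm:classification}
$X^{\fr}\cong X'^{\fr}$ if and only if there are Borel sets $\Gamma\subseteq\Erg(X^{\fr})$ and $\Gamma'\subseteq\Erg(X'^{\fr})$ of Gibbs measures such that $X_\Gamma\cong X'_{\Gamma'}$, the system $X^{\fr}\setminus X_\Gamma$ is dominated by $X'$, and $X'^{\fr}\setminus X'_{\Gamma'}$ is dominated by $X$.
\end{thm}

Over $\mathbb Z$ the ergodic Gibbs measures of an SFT are the maximal measures of its irreducible components. So this criterion has the same shape as the classification in \cite{BB}, with domination replacing the comparison of entropies and periods. In the next theorem a system of zero entropy takes the place of the period.

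\begin{thm}\label{thm:relative}
Let $\nu\in\Erg(X^{\fr})$ and $0<t<h(\nu)$. There is $\zeta\in\Erg(X)$ of zero entropy with the following property. Let $Y$ be a free Borel system whose ergodic measures have entropy at most $t$, and suppose that some equivariant Borel map $Y\to X$ sends each of them to $\zeta$. Then $Y$ embeds in $X$.
\end{thm}

Some structural hypothesis on $X$ is needed, since by the Jewett--Krieger theorem a uniquely ergodic subshift can be Bernoulli. The null sets cannot be removed either. By \cite{BBLW} and \cite{STD}, for $d\ge2$ there is a $\mathbb Z^d$-SFT $X_0$ that carries a factor of $(\Omega,\PP)$ but receives no everywhere defined equivariant Borel map from the free part of $\{0,1\}^{\mathbb Z^d}$. Yet $X_0\times\{0,1,2\}^{\mathbb Z^d}$ is $\log3$-universal, by Theorem \ref{thm:universal}.

The proof of Theorem \ref{thm:main} perturbs a random map repeatedly until it becomes deterministic and invertible. Each perturbation only exchanges words that have the same extensions, so we never leave $X$ and never have to glue. We use several known ideas. Approximating an isomorphism by joinings is the method of Burton and Rothstein \cite{BR}; see also \cite{QS}. Word exchanges appear in \cite{QT,M13,GP,BMP}. The concentration argument in Section \ref{sub:derandom} is a form of the blowing-up property \cite{MS}. The Cantor--Bernstein argument, and the idea of recording a measure in the frequency of a word, come from \cite{H13}.

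\subsection{Open problems}

Our results concern only free parts, and they do not cover the systems of \cite{CM,DWWZ} that have positive extender entropy or are not symbolic.

\begin{problem}
Does Theorem \ref{thm:universal} hold for sofic shifts over $\mathbb Z^d$?
\end{problem}

\begin{problem}
For which $\mathbb Z^d$-SFTs can the embeddings of Theorem \ref{thm:universal} be defined everywhere?
\end{problem}

Sections \ref{sec:sft} and \ref{sec:castles} contain preliminaries. Section \ref{sec:deduce} derives all the results from Theorem \ref{thm:main}(1), which is proved in Section \ref{sec:proof}.

\section{Shifts of finite type}\label{sec:sft}

We write $F\to\infty$ when the finite set $F\subseteq G$ becomes more and more left invariant. For finite $W\ni e$ put $\partial_WF=\{g\in F:WW^{-1}g\not\subseteq F\}$. Then $|\partial_WF|=o(|F|)$ as $F\to\infty$, and
\begin{equation}\label{eq:boundary}
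Wg\not\subseteq F\quad\Longrightarrow\quad Wg\cap F\subseteq\partial_WF .
\end{equation}

Let $A$ be a finite alphabet. The group acts on $A^G$ by $(gx)_h=x_{hg}$, and a subshift is a closed invariant set $X\subseteq A^G$. A word $u\in A^F$ \emph{occurs at} $g$ in $x$ if $(gx)_F=u$; it then occupies $Fg$. Let $[u]=\{x:x_F=u\}$.

Two words $u,u'\in A^F$ that occur in $X$ are \emph{interchangeable} if, for every $y\in A^{G\setminus F}$, the configuration $uy$ lies in $X$ exactly when $u'y$ does. Let $\langle u\rangle$ be the class of $u$ and $N(F)$ the number of classes. Replacing an occurrence of a word by an interchangeable word keeps a point in $X$. Since $X$ is closed, the same holds for any number of replacements on disjoint sets.

We say that $X$ has \emph{zero extender entropy} (compare \cite{FP}) if
\[
\log N(F)=o(|F|)\qquad\text{as }F\to\infty .
\]
If $X$ is an SFT defined by forbidden words on $W$, then by \eqref{eq:boundary} words of $X$ that agree on $\partial_WF$ are interchangeable. So SFTs have zero extender entropy. An invariant measure $\nu$ on $X$ is \emph{Gibbs} if $\nu[u]=\nu[u']$ whenever $u,u'$ are interchangeable. This is a closed condition.

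The next lemma will replace the usual marker words. It uses the fact that an ergodic $G$-action of positive entropy has finite stabilizers almost everywhere; this is due to Weiss, see \cite{M16}.

\begin{lem}\label{lem:marker}
Let $\nu\in\Erg(X)$ have positive entropy, and suppose that $\supp\nu$ meets $X^{\fr}$. For every $\delta>0$ there is a clopen partition $M$ of $X$ with $H_\nu(M)<\delta$ whose process is free. In particular $\nu$ is free.
\end{lem}

\begin{proof}
The measure $\nu$ has no atoms. So, given $\alpha>0$, there is a finite $W\ni e$ such that all cylinders on $W$ have measure less than $\alpha$. These cylinders generate. By subadditivity of entropy, one of the partitions $\{[u],[u]^c\}$ with $u\in A^W$ has a process of positive entropy.

The stabilizers of this process are finite. Their law is an ergodic conjugation-invariant probability measure on a countable set, so it is carried by a finite conjugacy class. Let $E$ be the union of the subgroups in this class.

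Choose a cylinder $C$ around a point of $\supp\nu\cap X^{\fr}$ with $\nu(C)<\alpha$ and $gC\cap C=\emptyset$ for $g\in E\setminus\{e\}$. Let $M$ be generated by $[u]$ and $C$. For small $\alpha$ we have $H_\nu(M)<\delta$. Almost every orbit contains a point $x\in C$. If $g$ fixes the $M$-name of that point, then $g\in E$ and $gx\in C$, so $g=e$.
\end{proof}

\section{Castles and joinings}\label{sec:castles}

\subsection{Castles}

We use the mean ergodic theorem and the Shannon--McMillan theorem \cite{Kie}, both as convergence in probability for $F\to\infty$.

A \emph{castle} in a $G$-space is a finite family of bases $B_i$ and finite shapes $F_i\ni e$ such that the levels $gB_i$, $g\in F_i$, are pairwise disjoint. It assigns to a point $y$ the disjoint \emph{tiles} $F_ig$, where $gy\in B_i$. By the Rokhlin lemma of Ornstein and Weiss \cite{OW,KL}, a free probability preserving action has castles covering measure arbitrarily close to $1$, with shapes as invariant as we like. On a compact zero-dimensional space the bases can be taken clopen, by regularity. We need bases that behave like typical points.

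\begin{lem}\label{lem:castle}
Let $\pi:E\to E'$ be a continuous equivariant map of compact metrizable zero-dimensional $G$-spaces, and let $\lambda$ be an invariant measure on $E$ with $\pi\lambda$ free. Let $\psi_F:E\to[0,1]$ be measurable, with $\int\psi_F\,d\lambda\le\varepsilon$ for all sufficiently invariant $F$. Then there is a clopen castle $(B_i,F_i)$ in $E'$, with shapes as invariant as desired, such that
\[
\pi\lambda\Big(E'\setminus\bigcup_iF_iB_i\Big)+\sum_i|F_i|\int_{\pi^{-1}B_i}\psi_{F_i}\,d\lambda\le4\varepsilon .
\]
\end{lem}

\begin{proof}
Take a castle $(D_j,F_j)$ in $\Omega$, with very invariant shapes, covering measure at least $1-\varepsilon$. Take a clopen castle $(C_k,L_k)$ in $E'$ covering measure at least $1-\varepsilon$, such that a proportion at least $1-\varepsilon$ of the elements $g\in L_k$ satisfy $F_jF_j^{-1}g\subseteq L_k$ for all $j$.

Choose $\omega\in\Omega$ at random, and subdivide each $L_k$ by the tiles of $\omega$ that it contains. This gives a clopen castle with base $gC_k$ and shape $F_j$ whenever $g\omega\in D_j$ and $F_jg\subseteq L_k$. It covers an expected measure of at least $(1-\varepsilon)^3$. The sets $gC_k$, $g\in L_k$, are disjoint, so the expectation of the sum in the statement is at most $\sum_j\PP(D_j)|F_j|\int\psi_{F_j}\,d\lambda\le\varepsilon$. Some $\omega$ does at least as well as the average.
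\end{proof}

When we modify a configuration tile by tile, we will \emph{spare} each tile, independently, with some probability $\eta>0$. A given finite set $\Lambda$ is then left unchanged with conditional probability at least $\eta^{|\Lambda|}$. Hence \emph{the support of the measure does not shrink}. All such probabilities will be dyadic rationals, so that the coins are continuous functions on $\Omega$. We freely identify $\Omega$ with a product of several independent copies of itself.

\subsection{Joinings}

Every Borel system is isomorphic to an invariant Borel subset of the shift $\mathsf Z=(\{0,1\}^{\mathbb N})^G$, and we regard it as one. The coordinates on $\mathsf Z\times X$ are $(z,x)$. For an invariant measure $\lambda$ on this space, $\mu$ and $\nu$ denote its marginals, and decorations on $\lambda$ pass to $\nu$.

Weak$^*$ neighborhoods of $\lambda$ are specified by finitely many \emph{tests}: functions $f$ with values in $[0,1]$ that depend only on $P(z)$ and $x_T$, for a clopen partition $P$ of $\mathsf Z$ and a finite set $T\ni e$. The \emph{$F$-average} of a test is
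\[
|F|^{-1}\sum_{g:\,Tg\subseteq F}f(gz,gx).
\]
It depends only on the $P$-name of $z$ on $F$ and on $x_F$. For any castle, $\int f\,d\lambda$ equals the mean of these averages over the tiles, weighted by size. The error is at most the uncovered measure plus a term that tends to zero as the shapes become invariant.

Put
\[
r(\lambda)=\liminf_{F\to\infty}\frac1{|F|}H_\lambda(x_F\mid z).
\]
The chain rule gives $H(P^F)+H(x_F\mid z)\le H(P^F,x_{RF})\le H(x_{RF})+|F|\,H(P\mid x_R)$ for finite $R\ni e$. Therefore
\begin{equation}\label{eq:entropy}
h(\nu)\ge h(\mu,P)+r(\lambda)-H_\lambda(P\mid x_R).
\end{equation}
Write $\kappa(\theta,n)=-\theta\log\theta-(1-\theta)\log(1-\theta)+\theta\log n$. By Fano's inequality, an $n$-valued variable that can be guessed with error probability at most $\theta\le\frac12$ has conditional entropy at most $\kappa(\theta,n)$. In particular, a stationary modification that changes $x_e$ with probability at most $\theta$ changes $h(\nu)$ and $r(\lambda)$ by at most $\kappa(\theta,|A|)$.

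\section{Embedding and universality}\label{sec:deduce}

\subsection{Generalities}

\begin{lem}\label{lem:CB}
Let $U,Y,Y_1,Y_2,\dots$ be Borel systems, and let $G$ act trivially on $\mathbb N$.
\begin{enumerate}
\item If $U$ and $Y$ embed in each other, then $U\cong Y$.
\item If $Y\times\mathbb N$ embeds in $U$, then $U\sqcup Y\cong U$.
\item If each $Y_j\times\mathbb N$ embeds in $U$, then $\bigsqcup_jY_j$ embeds in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Preimages of null sets under embeddings are null. So in (1), after removing countably many null sets, we may assume that both embeddings are everywhere defined. The Cantor--Bernstein bijection is then Borel and equivariant, as in \cite{H13}. For (2), shift the copies of $Y$. For (3), use (2) to write $U=U_1\sqcup V_1$ with $U_1\cong U$ and $V_1\cong Y_1$, then $U_1=U_2\sqcup V_2$ with $U_2\cong U$ and $V_2\cong Y_2$, and so on.
\end{proof}

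Given a clopen castle in $\Omega$, define the \emph{resampling} of $\nu\in\Erg(X)$ as follows. Draw $x\sim\nu$ and, independently, the tiles. Spare each tile with probability $\eta\in(0,1)$. On every other tile, replace the word of $x$ by an independent uniformly distributed member of its class. This is a random map from $\nu$ to $X$, and there are countably many such rules.

\begin{lem}\label{lem:resample}
Let $\nu'$ be the resampling of $\nu$ along $(B_i,F_i)$. Put $b_i=(1-\eta)\PP(B_i)$ and $\ell_\nu(F)=\int\log|\langle x_F\rangle|\,d\nu$. Then
\[
h(\nu')\ge\sum_ib_i\,\ell_\nu(F_i),\qquad
h(\nu')\ge h(\nu)+\sum_ib_i\big(\ell_\nu(F_i)-H_\nu(x_{F_i}\mid\langle x_{F_i}\rangle)\big).
\]
If $\nu$ is free and not Gibbs, some resampling of it is free and has larger entropy.
\end{lem}

\begin{proof}
Condition on the set of resampled tiles, which is independent of $x$. From a very invariant set $\Lambda$ remove the resampled tiles that are not contained in it, and call the remainder $\Lambda'$. Let $D$ record the classes of $x$ on the resampled tiles in $\Lambda'$, and the symbols of $x$ on the rest of $\Lambda'$. The new configuration $x'$ has the same $D$. Summing over the resampled tiles in $\Lambda'$, whose shapes we denote by $F$, we get
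\[
H(x'_{\Lambda'})=H(D)+\sum\ell_\nu(F),\qquad
H(x_{\Lambda'})\le H(D)+\sum H_\nu(x_F\mid\langle x_F\rangle).
\]
Average over the tiles, divide by $|\Lambda|$ and let $\Lambda\to\infty$. Since conditioning only lowers the entropy of $x'$, both inequalities follow.

If $\nu$ is not Gibbs, then $\ell_\nu(F)>H_\nu(x_F\mid\langle x_F\rangle)$ for some $F$, which we may translate so that it contains $e$. Use a castle with this single shape and a base of positive measure. The entropy increases and the support does not shrink, so $\nu'$ is free by Lemma \ref{lem:marker}.
\end{proof}

\begin{lem}\label{lem:zero}
Every $\nu\in\Erg(X)$ is a weak$^*$ limit of measures $\zeta\in\Erg(X)$ with $h(\zeta)=0$ and $\supp\zeta\supseteq\supp\nu$.
\end{lem}

\begin{proof}
The ergodic measures whose support contains $\supp\nu$ form a $G_\delta$ set $\mathcal S$, and entropy is upper semicontinuous. By Baire's theorem it suffices to show that measures of arbitrarily small entropy are dense in $\mathcal S$.

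Fix $\nu_1\in\mathcal S$, finitely many tests depending only on $x$, and $\varepsilon>0$. Call a word on $F$ typical if its $F$-averages are within $\varepsilon$ of the $\nu_1$-integrals. In every class that contains a typical word, select one. In a Bernoulli shift of entropy less than $\varepsilon$, independent of $x\sim\nu_1$, take a castle with very invariant shapes covering measure $1-\varepsilon$. Spare each tile with probability $\varepsilon$. On the other tiles, replace each typical word by the selected word of its class.

The resulting measure lies in $\mathcal S$ and agrees with $\nu_1$ on the tests up to $O(\varepsilon)$. Given the tiles, a configuration is described by one bit per tile, the class on each replaced tile, and the symbols on a remaining set of density at most $3\varepsilon$. So its entropy is at most $\varepsilon+3\varepsilon\log|A|+o(1)$, where the last term tends to zero as the shapes become invariant.
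\end{proof}

\subsection{Some proofs}

We now assume Theorem \ref{thm:main}(1) and prove the remaining results.

\begin{proof}[Proof of Theorem \ref{thm:main}(2) and Corollary \ref{cor:threshold}]
Let $\varphi$ be the embedding. For $\mu\in\Erg(Y)$, follow $\varphi$ by the first resampling rule, in a fixed list, that increases the entropy of $\varphi\mu$. Such a rule exists and has free image, by Lemmas \ref{lem:resample} and \ref{lem:marker}. The choice is Borel in $\mu$, so $Y$ is dominated.

The first assertion of the corollary is Theorem \ref{thm:main}(1) for a Borel system carrying a single invariant measure. If $Z$ is isomorphic to $\nu\in\Erg(X)$, then $c_X(Z)\ge h(\nu)$, and by Lemma \ref{lem:resample} the inequality is strict unless $\nu$ is Gibbs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4) are clear. Assume (4), and choose free factors $\nu_n$ of $(\Omega,\PP)$ on $X$ with $h(\nu_n)>t-1/n$. Let $Y$ be free, with all ergodic entropies less than $t$. Put $\lambda_\mu=\mu\times\nu_n$, where $n$ is least with $h(\nu_n)>h(\mu)$. This shows that $Y$ is dominated by $X$.
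\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bernoulli}]
Let $L\subseteq X^{\fr}$ and $L'\subseteq X'^{\fr}$ be the parts carrying the ergodic measures of entropy less than $h$. Both shifts are $h$-universal, so $L$ embeds in $X'$, necessarily in $L'$, and conversely. Hence $L\cong L'$, and we combine this isomorphism with the given one. For the last assertion, Bernoulli shifts over $G$ of equal entropy are isomorphic \cite{OW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Suppose that $\Gamma,\Gamma'$ exist, and put $Y=X^{\fr}\setminus X_\Gamma$. Then $X^{\fr}\cong X'_{\Gamma'}\sqcup Y$ embeds in $X'^{\fr}\sqcup Y\cong X'^{\fr}$. By symmetry and Lemma \ref{lem:CB}, the free parts are isomorphic.

Conversely, let $\varphi$ be an isomorphism. Let $\Gamma$ be the set of $\mu\in\Erg(X^{\fr})$ such that $\mu$ and $\varphi\mu$ are both Gibbs, and let $\Gamma'=\varphi\Gamma$. Consider $\mu\notin\Gamma$. If $\varphi\mu$ is not Gibbs, apply $\varphi$ and then the first resampling that increases entropy. Otherwise $\mu$ is not Gibbs, and we resample first and then apply $\varphi$. Either way we get a random map to $X'$ with free image of entropy greater than $h(\mu)$, and its joining is Borel in $\mu$. The other domination is symmetric.
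\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
We have $\ell_\nu(F)\ge H_\nu(x_F)-\log N(F)\ge(h(\nu)-o(1))|F|$. So some resampling rule satisfies $\sum_ib_i\ell_\nu(F_i)>t$. This sum is continuous in $\nu$, so the inequality persists for some $\zeta$ as in Lemma \ref{lem:zero}. The resampling of $\zeta$ then has entropy greater than $t$, and it is free by Lemma \ref{lem:marker}. Following the given map $Y\to X$ by this resampling shows that $Y$ is dominated.
\end{proof}

\section{Proof of the embedding theorem}\label{sec:proof}

\subsection{Moves}

Until Section \ref{sub:limit} we fix a free ergodic measure $\mu$ on $\mathsf Z$. Every $\lambda$ below is the joining of a random map from $\mu$ to $X$.

A \emph{move} is a pair $(\Psi,p)$, where $p\in[0,1]$ and
\[
\Psi:\mathsf Z\times X\times\Omega\times\{0,1\}^G\to X
\]
is continuous and equivariant. It transforms $\lambda$ into the law of $(z,\Psi(z,x,\omega,\xi))$. Here $(z,x)\sim\lambda$, $\omega\sim\PP$ and $\xi$ are independent, and $\xi$ is i.i.d.\ with $\Pr(\xi_e=1)=p$. The result is again the joining of a random map, and it depends continuously on $p$. There are only countably many maps $\Psi$.

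We construct three moves. The first makes $z$ nearly a function of $x$, the second makes $x$ nearly a function of $z$, and the third adjusts the frequency of a word. Only the third uses $\xi$, so their composition is again a move.

\subsection{Coding $z$}

\begin{lem}\label{lem:code}
Suppose that $\Delta=h(\nu)-h(\mu)>0$ and that $\supp\nu$ meets $X^{\fr}$. Let $\mathcal U$ be a neighborhood of $\lambda$, let $P$ be a clopen partition of $\mathsf Z$, and let $\theta>0$. Some move produces $\lambda'\in\mathcal U$ such that $\supp\nu'\supseteq\supp\nu$, $r(\lambda')\ge\Delta/2$, and, for some finite $R$, a function of $x_R$ equals $P(z)$ with $\lambda'$-probability greater than $1-\theta$.
\end{lem}

\begin{proof}
Refine $P$ so that the tests defining $\mathcal U$ depend on $z$ only through $P(z)$. Let $h_1=h(\mu,P)$ and $h_2=h(\nu)$, and let $h_{12}$ be the entropy of the joint process of $P$-names and $x$. Then $h_2-h_1\ge\Delta$. Put $\delta=\Delta/35$, and let $\varepsilon>0$ be small.

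\emph{Types.} Take $M$ from Lemma \ref{lem:marker} with $H_\nu(M)<\delta$, and let $W\ni e$ be such that $M(x)$ depends only on $x_W$. The \emph{type} $t(u)$ of a word $u$ on $F$ consists of its class $\langle u\rangle$, its restriction to $\partial_WF$, and the $M$-symbols it determines at the sites $g$ with $Wg\subseteq F$. By \eqref{eq:boundary}, replacing words on disjoint tiles by words of the same type leaves the entire $M$-name of $x$ unchanged.

The first two components of the type take $e^{o(|F|)}$ values. By the Shannon--McMillan theorem for the $M$-process, there are sets $\mathcal T_F$ of at most $e^{2\delta|F|}$ types such that $\nu(t(x_F)\in\mathcal T_F)\to1$.

\emph{Lists.} Let $\pi$ be a $P$-name on $F$ and $u$ a word on $F$. Call $(\pi,u)$ \emph{typical} if
\begin{itemize}
\item $t(u)\in\mathcal T_F$;
\item $-|F|^{-1}\log$ of $\mu[\pi]$, $\nu[u]$ and $\lambda[\pi,u]$ are within $\delta$ of $h_1$, $h_2$ and $h_{12}$, respectively;
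\item the $F$-averages of the tests are within $\varepsilon$ of their $\lambda$-integrals.
\end{itemize}
The typical pairs have total probability tending to $1$.

Form a bipartite graph with an edge from the left vertex $(\pi,t(u))$ to the right vertex $u$ for each typical pair $(\pi,u)$. Right vertices have degree at most $e^{(h_{12}-h_2+2\delta)|F|}$, and there are at most $e^{(h_1+3\delta)|F|}$ left vertices. Call a left vertex \emph{rich} if its degree is at least $e^{(h_{12}-h_1-5\delta)|F|}$. Each typical pair has probability at most $e^{-(h_{12}-\delta)|F|}$. So the typical pairs whose left vertex is not rich have total probability at most $e^{-\delta|F|}$. Call the other typical pairs \emph{good}.

The degree of a rich vertex exceeds every right degree by a factor of at least $e^{(\Delta-7\delta)|F|}=e^{4\Delta|F|/5}$. By Hall's theorem, for very invariant $F$ we can assign to the rich vertices pairwise disjoint \emph{lists} of neighbors, whose common size is a power of $2$ and at least $e^{3\Delta|F|/4}$.

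\emph{The move.} Apply Lemma \ref{lem:castle} to the map $(z,x)\mapsto(M\text{-name of }x)$, with $\psi_F$ the indicator that the pair seen on $F$ is not good. Spare each tile with probability $\varepsilon$. On each remaining tile that carries a good pair $(\pi,u)$, replace $u$ by an independent uniform member of the list of $(\pi,t(u))$. The identity lies in a rewritten tile with probability at least $1-5\varepsilon$.

Rewritten tiles carry typical pairs, so $\lambda'\in\mathcal U$ if $\varepsilon$ is small. Given $z$, the old configuration and the coins, the new words are independent and uniform on their lists. Hence $r(\lambda')\ge(1-5\varepsilon)\cdot3\Delta/4\ge\Delta/2$.

Finally, the new configuration has the same $M$-name as the old one, so it determines the tiles by a local rule. Since the lists are disjoint, the word on a rewritten tile determines $\pi$. This recovers $P(z)$ with error probability at most $5\varepsilon<\theta$.
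\end{proof}

\subsection{Removing the randomness}\label{sub:derandom}

On a large tile we would like to replace $x$ by a word that depends only on $z$. We cannot change the class of the word on the tile. The point of the next proof is that one target word, chosen using $z$ alone, lies close to almost every class that we meet.

\begin{lem}\label{lem:derandom}
Let $\mathcal U$ be a neighborhood of $\lambda$ and let $\eta\in(0,1)$ be dyadic. Some move produces $\lambda'\in\mathcal U$ such that $\supp\nu'\supseteq\supp\nu$, $r(\lambda')\ge\eta\,r(\lambda)$, and a function of $z$ equals $x_e$ with $\lambda'$-probability at least $1-2\eta$.
\end{lem}

\begin{proof}
Let $\lambda$ be the joining of $\Phi$, and let $\varepsilon>0$ be small. Implied constants will depend only on the tests defining $\mathcal U$. Choose a continuous equivariant $\Phi_0:\mathsf Z\times\Omega\to A^G$ with $\Pr(\Phi(z,\omega)_e\ne\Phi_0(z,\omega)_e)<\varepsilon$. Let $W$ be a finite set such that $\Phi_0(z,\omega)_e$ depends on $\omega$ only through $\omega_W$.

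Let $d_F$ be the normalized Hamming distance on $F$. Call $(z,\omega)$ \emph{faithful} if $d_F(\Phi(z,\omega),\Phi_0(z,\omega))\le\varepsilon$. By the ergodic theorem this has probability tending to $1$ as $F\to\infty$.

Fix $z$ and a class $c$ of words on $F$, and put
\[
\rho_{z,c}(\omega)=\min_{u\in c}d_F(\Phi_0(z,\omega),u).
\]
This function depends on at most $|W||F|$ independent coordinates of $\omega$, and changing one of them changes it by at most $|W|/|F|$. McDiarmid's bounded differences inequality \cite{McD} gives
\[
\PP\big(|\rho_{z,c}-\EE\rho_{z,c}|>\varepsilon\big)\le\beta_F:=2\exp\big(-2\varepsilon^2|F|/|W|^3\big).
\]
Let $\Omega_{z,c}$ be the set of $\omega$ such that $(z,\omega)$ is faithful and $\Phi(z,\omega)_F\in c$. On this set $\rho_{z,c}\le\varepsilon$. So if $\PP(\Omega_{z,c})>\beta_F$, then $\EE\rho_{z,c}\le2\varepsilon$. The other sets $\Omega_{z,c}$ have total measure at most $N(F)\beta_F$, which tends to $0$ because $X$ has zero extender entropy. Consequently, if $(z,x)\sim\lambda$ and $\omega'\sim\PP$ are independent, then
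\begin{equation}\label{eq:close}
\EE\,\rho_{z,\langle x_F\rangle}(\omega')\le2\varepsilon+o(1)\qquad\text{as }F\to\infty .
\end{equation}

For given $\omega'$ define the \emph{target word} $w_F(z)=\Phi_0(z,\omega')_F$. Let $\psi_F(z,x)$ be the sum, truncated at $1$, of
\begin{itemize}
\item the distance from $w_F(z)$ to the class $\langle x_F\rangle$;
\item the deviations of the $F$-averages of the tests from their $\lambda$-integrals, both at $(z,w_F(z))$ and at $(z,x)$.
\end{itemize}
By \eqref{eq:close} and the ergodic theorem, the mean of $\psi_F$ over $z$, $x$ and $\omega'$ is $O(\varepsilon)$ for all sufficiently invariant $F$. For each such $F$, fix one $\omega'$ for which $\int\psi_F\,d\lambda=O(\varepsilon)$. Now $w_F$ is a continuous function of $z$ alone.

Apply Lemma \ref{lem:castle} to the projection $(z,x)\mapsto z$. Spare each tile with probability $\eta$. On every other tile $Fg$, replace the word of $x$ by the member of its class nearest to $w_F(gz)$, breaking ties by a fixed order.

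The new symbol at $e$ agrees with the symbol of the target word, a function of $z$, with probability at least $1-\eta-O(\varepsilon)$. The averages of the tests are correct up to a mean error $O(\varepsilon)$, on spared and rewritten tiles alike. So $\lambda'\in\mathcal U$ for small $\varepsilon$.

It remains to bound $r(\lambda')$. Let $U$ be the set of sites outside the rewritten tiles. Given $z$, it is independent of $x$ and contains each site with probability at least $\eta$. Shearer's inequality gives, for the new configuration $x'$ and any finite $\Lambda$,
\[
H(x'_\Lambda\mid z)\ge H(x_{\Lambda\cap U}\mid z,U)\ge\eta\,H(x_\Lambda\mid z).\qedhere
\]
\end{proof}

\subsection{Coding $\mu$}

Different ergodic measures must receive different images. We arrange this by prescribing the frequency of one word.

A \emph{switch} consists of the following data: interchangeable words $u,u'$ on a finite set $F$, and a word $v$ of $X$ on $K=FF^{-1}F$ extending $u$, such that $u'$ does not occur in $v$ at any $g\in F^{-1}F$. Let $v'$ be $v$ with $u$ replaced by $u'$, and let $f=1_{[u']}$. Then $v$ and $v'$ are interchangeable. The translates $Fg$ that meet $F$ are those with $g\in F^{-1}F$, and they lie in $K$. So replacing an occurrence of $v$ by $v'$ creates a fixed number $k\ge1$ of occurrences of $u'$ and destroys none. There are countably many switches.

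\begin{lem}\label{lem:switch}
If $h(\nu)>0$, there is a switch with $\nu[v]>0$.
\end{lem}

\begin{proof}
We have $H_\nu(x_F)-\log N(F)\ge(h(\nu)-o(1))|F|$. So for very invariant $F$, some word $u$ with $\nu[u]>0$ has more than $|F|^2$ words in its class. Extend $u$ to $v$ with $\nu[v]>0$. At most $|F|^2$ words occur in $v$ at the positions $g\in F^{-1}F$, so a suitable $u'$ exists.
\end{proof}

\begin{lem}\label{lem:adjust}
Fix a switch, a dyadic $\theta\in(0,\frac12)$ and a finite $R\ni e$. There are $q\ge\theta/(4|K|^2)$ and maps $\Psi^+,\Psi^-$ with the following properties, for all $\lambda$ and $p$. The moves $(\Psi^\pm,p)$ change $x_R$ with probability at most $\theta$, and do not shrink the support of $\nu$. They change $\int f\,d\nu$ by $pqk\,\nu[v]$ and $-pqk\,\nu[v']$, respectively. If $p>0$ and $\nu[v]>0$, then $[v']$ has positive measure after $(\Psi^+,p)$.
\end{lem}

\begin{proof}
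Take a clopen castle in $\Omega$ covering measure at least $\frac12$, whose shapes $L$ are so invariant that at least half of the elements $s\in L$ satisfy $Ks\subseteq L\setminus\partial_RL$. In each shape fix a maximal disjoint family of such sets $Ks$. It has at least $|L|/(2|K|^2)$ members. Spare each tile with probability $1-\theta$, and let $S$ be the set of selected positions $s$ in the remaining tiles. Its density $q$ is at least $\theta/(4|K|^2)$.

The map $\Psi^+$ replaces $v$ by $v'$ at each $s\in S$ where $\xi_s=1$ and $v$ occurs. The map $\Psi^-$ does the reverse. The sets $Ks$, $s\in S$, are disjoint, and $S$ and $\xi$ are independent of $x$. This gives the changes in $\int f\,d\nu$ and the last assertion. By \eqref{eq:boundary}, $x_R$ can change only if $e$ lies in a tile that is not spared, which has probability at most $\theta$.
\end{proof}

The bound on $q$ does not depend on $R$. So we can correct a frequency by a definite amount without spoiling a decoder, however large its window.

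\subsection{The inductive step}

Fix a switch and a number $\tau$. Call $\lambda$ \emph{admissible} if
\[
h(\nu)>h(\mu),\qquad\supp\nu\cap X^{\fr}\ne\emptyset,\qquad\nu[v],\ \nu[v']>0,\qquad\int f\,d\nu=\tau .
\]

\begin{prop}\label{prop:step}
Let $\lambda$ be admissible, let $\mathcal U$ be a neighborhood of $\lambda$, let $P$ be a clopen partition of $\mathsf Z$, and let $\varepsilon>0$. Some move $(\Psi,p)$ produces an admissible $\lambda'\in\mathcal U$ with $\supp\nu'\supseteq\supp\nu$ and
\[
H_{\lambda'}(P\mid x)<\varepsilon,\qquad H_{\lambda'}(x_e\mid z)<\varepsilon .
\]
Moreover, $p$ is the only parameter for which $\Psi$ gives $f$ the integral $\tau$.
\end{prop}

\begin{proof}
The order of the choices matters. Put $\Delta=h(\nu)-h(\mu)$.
\begin{enumerate}
\item Choose a dyadic $\eta<\frac16$ with $\kappa(3\eta,|A|)<\varepsilon$, and put $\gamma=\eta\Delta/2$.
\item Refine $P$ so that $h(\mu,P)>h(\mu)-\gamma/4$.
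\item Choose a dyadic $\theta<\eta$ with $\kappa(2\theta,|P|+|A|)<\min(\varepsilon,\gamma/4)$. Take it so small that, for some open neighborhood $\mathcal U'$ of $\lambda$, every stationary modification changing $x_e$ with probability at most $\theta$ takes $\mathcal U'$ into $\mathcal U$.
\item Shrink $\mathcal U'$ so that the $X$-marginal $\sigma$ of each of its members satisfies
\begin{equation}\label{eq:reach}
\Big|\int f\,d\sigma-\tau\Big|<\frac{\theta}{4|K|^2}\min(\sigma[v],\sigma[v']).
\end{equation}
This is an open condition, and it holds at $\lambda$.
\end{enumerate}

Lemma \ref{lem:code} gives $\lambda_1\in\mathcal U'$ with $r(\lambda_1)\ge\Delta/2$, and a decoder that guesses $P(z)$ from $x_R$ with error probability less than $\theta$. We may assume $e\in R$. The event that the decoder errs is clopen, so the bound on its probability is an open condition. Lemma \ref{lem:derandom} therefore gives $\lambda_2\in\mathcal U'$ for which the same decoder errs with probability less than $\theta$, $r(\lambda_2)\ge\gamma$, and $x_e$ is guessed from $z$ with error probability at most $2\eta$.

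Now apply Lemma \ref{lem:adjust} with these $\theta$ and $R$. By \eqref{eq:reach}, for a suitable sign there is a unique $p$ that brings the integral of $f$ back to exactly $\tau$. The result $\lambda'$ lies in $\mathcal U$, and none of the three moves has shrunk the support.

The two error probabilities are now less than $2\theta$ and $3\eta$. Hence $H_{\lambda'}(P\mid x_R)<\min(\varepsilon,\gamma/4)$ and $H_{\lambda'}(x_e\mid z)<\varepsilon$. Also $r(\lambda')>3\gamma/4$. By \eqref{eq:entropy},
\[
h(\nu')>h(\mu)-\tfrac14\gamma+\tfrac34\gamma-\tfrac14\gamma>h(\mu).
\]
So $\lambda'$ is admissible.
\end{proof}

\subsection{Passing to the limit}\label{sub:limit}

Let $Y\subseteq\mathsf Z$ be dominated by $X$, with joinings $\lambda_\mu$ and images $\nu_\mu$. For each switch and each dyadic $\theta\in(0,\frac12)$, fix $q$ and $\Psi^+$ from Lemma \ref{lem:adjust} with $R=\{e\}$. A \emph{seed} for $\mu$ is a switch, such a $\theta$, and a nonempty open interval $I$ with rational endpoints, satisfying
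\[
\kappa(\theta,|A|)<h(\nu_\mu)-h(\mu),\qquad
I\subseteq\Big(\int f\,d\nu_\mu,\ \int f\,d\nu_\mu+qk\,\nu_\mu[v]\Big).
\]
By Lemma \ref{lem:switch}, every $\mu$ has a seed. There are countably many possible seeds, and having a given seed is a Borel condition on $\mu$.

\begin{prop}\label{prop:seed}
If all $\mu\in\Erg(Y)$ have a common seed, then $Y$ embeds in $X^{\fr}$.
\end{prop}

\begin{proof}
Choose a Borel injection $\tau:\Erg(Y)\to I$. For each $\mu$ there is a unique $p\in(0,1)$ such that $(\Psi^+,p)$, applied to $\lambda_\mu$, gives $f$ the integral $\tau(\mu)$. The resulting joining $\lambda^0$ is admissible for $\tau(\mu)$, by Lemma \ref{lem:adjust} and the choice of $\theta$. It is a Borel function of $\mu$.

Fix a refining sequence $P_n$ of clopen partitions generating the Borel sets of $\mathsf Z$, finite sets $R_n\nearrow G$, a metric for the weak$^*$ topology, and a list of all pairs $(\Psi,m)$ with $m\in\mathbb N$. We define admissible joinings $\lambda^n$ and integers $m_n$ recursively.

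Given $\lambda^{n-1}$ and a map $\Psi$, consider the least $p$, if there is one, for which the move $(\Psi,p)$ gives $f$ the integral $\tau(\mu)$. Take the first pair $(\Psi,m)$ for which this $p$ exists and for which, with $m_n=m$, the resulting joining $\lambda^n$ satisfies
\begin{enumerate}
\item $h(\nu^n)>h(\mu)$ and $\supp\nu^n\supseteq\supp\nu^{n-1}$;
\item $\lambda^n$ is within distance $2^{-n}$ of $\lambda^{n-1}$;
\item $H_{\lambda^n}(P_j\mid x_{R_{m_j}})<1/j$ and $H_{\lambda^n}(x_e\mid P_{m_j})<1/j$ for $1\le j\le n$.
\end{enumerate}
The conditions in (3) with $j<n$ are open and hold at $\lambda^{n-1}$. So such a pair exists, by Proposition \ref{prop:step} and the martingale theorem. By (1), $\lambda^n$ is admissible. All the conditions are Borel, so $\lambda^n$ is a Borel function of $\mu$.

Let $\bar\lambda_\mu=\lim_n\lambda^n$. It is Borel in $\mu$, its first marginal is $\mu$, and its second marginal $\bar\nu_\mu$ satisfies $\int f\,d\bar\nu_\mu=\tau(\mu)$. The inequalities in (3) pass to the limit as weak inequalities. Hence, under $\bar\lambda_\mu$, we have $H(P_j\mid x)=0$ for every $j$, and $H(x_e\mid z)=0$. By invariance, $\bar\lambda_\mu$ is the graph of an isomorphism from $(\mathsf Z,\mu)$ to $(X,\bar\nu_\mu)$. In particular $\bar\nu_\mu$ is ergodic and free.

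\emph{Decoding.} Let $\varphi_\mu$ be this isomorphism and $\chi_\mu$ its inverse. They can be chosen jointly Borel in $\mu$ and the point. Indeed, $\varphi_\mu(z)_g$ is the symbol $a$ for which $\bar\lambda_\mu(x_e=a\mid P_n)(gz)\to1$, and $P_j(\chi_\mu(x))$ is found in the same way by conditioning on $x_{R_n}$.

Put $\varphi(y)=\varphi_{\mu_y}(y)$. This Borel map is equivariant where defined. Let $Y_0$ be the set of $y$ such that
\[
\varphi(y)\in X^{\fr},\qquad\int f\,d\mu_{\varphi(y)}=\tau(\mu_y),\qquad\chi_{\mu_y}(\varphi(y))=y,
\]
where $\mu_{\varphi(y)}$ is the ergodic component of $\varphi(y)$ in $X$. The set $Y_0$ is Borel and full, and so is the intersection of its translates. On $Y_0$ the point $\varphi(y)$ determines $\tau(\mu_y)$, hence $\mu_y$, and hence $y$. So $\varphi$ is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Sort the measures in $\Erg(Y)$ by their first seed in a fixed list. This splits a full subset of $Y$ into countably many invariant Borel sets $Y_j$. Each $Y_j\times\mathbb N$ is dominated by $X$ through copies of the same joinings, and its measures have a common seed. So it embeds in $X^{\fr}$ by Proposition \ref{prop:seed}. By Lemma \ref{lem:CB}(3), $Y$ embeds in $X^{\fr}$.

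This conclusion applies equally to the dominated system $Y\times\mathbb N$. Lemma \ref{lem:CB}(2) then gives $X^{\fr}\sqcup Y\cong X^{\fr}$.
\end{proof}

\end{document}
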